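\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Weak mixing without renormalization]{Weak mixing for interval exchange
transformations and translation flows without renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorems of Avila and Forni that
weak mixing is typical among interval exchange transformations other than
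rotations, and among translation flows in genus $g\geq 2$. The main step uses
only an integration by parts, the $L^2$ bound for the Hilbert transform and a
logarithmic cutoff.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 2$ and a permutation $\pi$ of $\{1,\dots,d\}$ which is
\emph{irreducible}: no set $\{1,\dots,k\}$ with $0<k<d$ is invariant. Consider
the linear forms on $\R^d$
\begin{equation}\label{forms}
\beta_i=\sum_{j\leq i}\lambda_j,\qquad
\gamma_i=\sum_{\pi(j)\leq i}\lambda_j,\qquad
w_i=\gamma_{\pi(i)}-\beta_i=\gamma_{\pi(i)-1}-\beta_{i-1},
\end{equation}
with $\beta_0=\gamma_0=0$. For $\lambda\in\R^d_+$, the \emph{interval exchange
transformation} (i.e.t.) $f=f(\lambda,\pi)$ is the bijection of
$I=[0,\beta_d)$ which translates each interval $I_i=[\beta_{i-1},\beta_i)$ by
$w_i$. Thus $f(I_i)=[\gamma_{\pi(i)-1},\gamma_{\pi(i)})$.

Such a map is never mixing for Lebesgue measure \cite{Ka}, and it is uniquely
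ergodic for almost every $\lambda$ \cite{M}, \cite{V1}. If
$\pi(i+1)\equiv\pi(i)+1 \pmod d$ for $1\leq i<d$, then $\pi$ is called a
\emph{rotation}, and $f$ is a rotation of the circle. For the other
permutations, typical weak mixing was obtained by Katok and Stepin \cite{KS}
when $d=3$, and by Veech \cite{V2} for the permutations now called of type W.
Nogueira and Rudolph \cite{NR} excluded continuous eigenfunctions in general.
The problem was settled by Avila and Forni \cite{AF}, whose theorem we reprove
here.

\begin{thmA}
If $\pi$ is irreducible and is not a rotation, then $f(\lambda,\pi)$ is weakly
mixing for Lebesgue almost every $\lambda\in\R^d_+$.
\end{thmA}

We use the spectral form of the definition \cite{CFS}: an invertible
transformation or a flow preserving a finite measure is \emph{weakly mixing}
if all its eigenfunctions in $L^2$ are constant.

\subsection{Translation flows}

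A non-zero holomorphic $1$-form $\omega$ on a compact Riemann surface $M$ gives
a flat metric with cone points, and for each $\theta\in S^1$ an area preserving
flow $F_\theta$ along the straight lines of direction $\theta$. The pairs
$(M,\omega)$ whose zeros have prescribed orders $\kappa$ form a \emph{stratum}
$\HH(\kappa)$. The relative periods of $\omega$ are local coordinates on the
stratum and define its Lebesgue measure class. The second theorem of \cite{AF}
is the following.

\begin{thmB}
In every stratum $\HH(\kappa)$ of genus $g\geq 2$, almost every $(M,\omega)$ has
the property that $F_\theta$ is weakly mixing for almost every $\theta\in S^1$.
\end{thmB}

Avila and Delecroix \cite{AD} treated Veech surfaces. Arana-Herrera, Chaika and
Forni \cite{ACF} then determined all the surfaces which are weakly mixing in
almost every direction. We obtain their criterion along the way
(Theorem~\ref{criterion}).

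\subsection{Averaging over directions}

The proof in \cite{AF} goes through Rauzy--Zorich renormalization. It combines
Veech's criterion for eigenvalues, the positivity of the second Lyapunov
exponent \cite{F2}, and a probabilistic exclusion of parameters. The
quantitative versions \cite{AL}, \cite{AFS} develop the same scheme, and
\cite{ACF} relies on the measure classification and orbit closure theorems of
Eskin, Mirzakhani and Mohammadi. None of this is needed below. We work on one
fixed surface and show that, in almost every direction, every eigenfunction is
a plane wave. Plane waves are then excluded by linear algebra.

The closest earlier work is a pair of preprints by OpenAI \cite{O1}, \cite{O2}
on irrational triangular billiards, which build on the harmonic analysis of
Forni \cite{F1} and Forni and Moll \cite{FM}. The general plan is theirs: one
cuts off a bounded solution of the transport equation near the cone points,
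smooths it, and applies an energy identity which couples different directions,
to conclude that its transverse derivative vanishes. Our Lemma~\ref{average} is
a form of their energy estimate \cite[\S 4]{O1}, with the Hilbert transform in
place of angular Fourier series. It is also a variant of the velocity averaging
lemmas of kinetic theory \cite{GLPS}.

Three further ingredients lead to Theorems A and B. First, the eigenvalue in
\cite{O2} is the same in all directions, whereas here it may depend on the
direction in an arbitrary way. We remove it by the classical passage to
$M\times M$. Second, we use the standard logarithmic cutoff, taken in the flat
metric stretched by the Teichm\"uller deformation. Its energy is small however
degenerate that metric may be. So no recurrence is required, and the orbit
averages and two successive weak limits of \cite{O1}, \cite{O2} are replaced by
a direct estimate. Third, for permutations not of type W, we glue $d$
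rectangles into a surface whose translation flows are suspensions of i.e.t.'s
with permutation $\pi$ and \emph{constant} roof function.

Unlike \cite{AL} and \cite{AFS}, the argument gives no rates and no bound on
the dimension of the exceptional set.

\subsection{Outline}

Section~\ref{background} fixes notation and constructs the cutoff. The result
on plane waves is proved in Section~\ref{exclusion}. Theorems A and B are
deduced from it in Sections~\ref{iet} and~\ref{flows}.

For permutations of type W, Theorem A is the older theorem of Veech, which
\cite{AF} quotes without proof. The appendix contains a direct proof of it, so
that the paper depends only on textbook facts.

\section{Background}\label{background}

We write $e(t)=\exp(2\pi i t)$. Unless otherwise indicated, norms and inner
products are those of $L^2$.

\subsection{Translation surfaces}

A \emph{translation surface} will be a compact surface $M$, not necessarily
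connected, with a finite set $\Sigma$ meeting every component and an atlas on
$M_0=M\setminus\Sigma$ whose coordinate changes are translations. Each point of
$\Sigma$ is required to be a cone point whose angle is a positive multiple of
$2\pi$. Examples are the pairs $(M,\omega)$ above, with $\omega=dx+i\,dy$, and
the surfaces obtained from finitely many polygons by gluing sides in pairs by
translations, with $\Sigma$ the set of vertices. Let $\Theta$ be the sum of the
cone angles.

On $M_0$ we have the commuting vector fields
\[
X=\partial_x,\qquad Y=\partial_y,\qquad Z_s=Y+sX\quad(s\in\R).
\]
The flow $F^s$ of $Z_s$ is defined for all times outside a null set and
preserves area. It is the flow $F_\theta$ with $s=\cot\theta$, up to a constant
change of speed. A function on $M$ is a \emph{plane wave} if there is
$(\xi,\eta)\in\R^2$ such that, in each connected chart, the function agrees
almost everywhere with a constant multiple of $e(\xi x+\eta y)$. We always take
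the representative which is smooth on $M_0$.

Let $N=M_0\times M_0$. The same letters $X$, $Y$, $Z_s$ will denote the
diagonal vector fields on $N$, so that $X(a\otimes b)=Xa\otimes b+a\otimes Xb$.
They have constant coefficients in product charts. Derivatives are taken in the
sense of distributions on the open manifolds $M_0$ and $N$.

\subsection{A cutoff function}

For $s\in\R$ and $L>0$, give $M$ the flat metric in which $LZ_s$ and $L^{-1}X$
are orthonormal. Let $\rho=\rho_{s,L}$ be the distance to $\Sigma$ in this
metric.

\begin{lemma}\label{cutoff}
Assume that $M$ has area $1$. Let $0<\delta<1$ and
$\sigma=2(\Theta/\ln\delta^{-1})^{1/2}$. For all $s$ and $L$ there is a
Lipschitz function $\chi:N\to[0,1]$, depending continuously on $s$ and supported
in the compact set $\{(p,q):\rho(p),\rho(q)\geq\delta^2\}$, such that
\[
\|1-\chi\|\leq\sigma,\qquad \|Z_s\chi\|\leq\sigma L^{-1},\qquad
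\|X\chi\|\leq\sigma L.
\]
\end{lemma}

\begin{proof}
The new metric has the same area form and the same cone angles as the original
one. Every $p\in M_0$ is the endpoint of a straight segment of length $\rho(p)$
issuing from $\Sigma$. Polar coordinates at the points of $\Sigma$ therefore
give
\begin{equation}\label{polar}
\int_M G(\rho)\leq\Theta\int_0^\infty G(r)\,r\,dr
\qquad\text{for every Borel function } G\geq0.
\end{equation}
Let $\psi(r)$ be $0$ for $r\leq\delta^2$, $1$ for $r\geq\delta$, and
$\ln(r/\delta^2)/\ln\delta^{-1}$ in between. By \eqref{polar},
\[
\int_M\psi'(\rho)^2\leq\frac{\Theta}{\ln\delta^{-1}}=\frac{\sigma^2}{4},
\qquad
\int_M(1-\psi(\rho))^2\leq\frac{\Theta\delta^2}{2}\leq\frac{\sigma^2}{4}.
\]
Since $|LZ_s\rho|\leq1$ and $|L^{-1}X\rho|\leq1$ almost everywhere, we can take
$\chi(p,q)=\psi(\rho(p))\psi(\rho(q))$.
\end{proof}

\section{Exclusion of eigenfunctions other than plane waves}\label{exclusion}

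This section is devoted to the following theorem.

\begin{thm}\label{main}
Let $M$ be any translation surface. For almost every $s\in\R$, every
eigenfunction of $F^s$ is a plane wave.
\end{thm}

Let $\WW$ be the space of real functions $g\in L^2(N)$ with compact support in
$N$ such that $Xg,Yg\in L^2(N)$. Fix an interval $A\subset\R$ of length $1$.

\begin{lemma}\label{average}
Let $g_s\in\WW$, $s\in A$, be a family such that $a_s=Z_sg_s$ and $b_s=Xg_s$
define functions $a,b\in L^2(A\times N)$. Then
\[
\Big\|\int_A Xg_s\,ds\Big\|^2\leq
2\pi\,\|a\|_{L^2(A\times N)}\,\|b\|_{L^2(A\times N)}.
\]
\end{lemma}

\begin{proof}
We have $\la Yg,Xh\ra=\la Xg,Yh\ra$ for $g,h\in\WW$. Indeed, for smooth $h$ both
sides equal $-\la g,XYh\ra$, and the general case follows by a partition of
unity and mollification in charts. Hence
\[
(s-r)\la b_s,b_r\ra=\la a_s,b_r\ra-\la b_s,a_r\ra,\qquad s,r\in A.
\]
For $t>0$ let $K_t(s)=s/(s^2+t^2)$. The Fourier transform of $K_t$ is
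$-i\pi\operatorname{sgn}(\nu)e^{-t|\nu|}$, so convolution with $K_t$ has norm at
most $\pi$ on $L^2(\R)$. Multiplying the last identity by $K_t(s-r)$ and
integrating, we get
\begin{align*}
\iint_{A\times A}\frac{(s-r)^2}{(s-r)^2+t^2}\la b_s,b_r\ra\,ds\,dr
&=2\iint_{A\times A}K_t(s-r)\la a_s,b_r\ra\,ds\,dr\\
&\leq2\pi\,\|a\|_{L^2(A\times N)}\,\|b\|_{L^2(A\times N)}.
\end{align*}
As $t\to0$, the left side tends to $\|\int_Ab_s\,ds\|^2$ by dominated
convergence.
\end{proof}

\begin{lemma}\label{invariant}
For almost every $s\in\R$, every $U\in L^2(N)$ which is invariant under
$F^s\times F^s$ satisfies $XU=0$.
\end{lemma}

\begin{proof}
After a homothety, $M$ has area $1$. Let $P_s$ be the orthogonal projection of
$L^2(N)$ onto the invariant functions of $F^s\times F^s$. We must show that, for
almost every $s$, we have $P_sX\zeta=0$ for all real $\zeta\in C_c^\infty(N)$.
Since $L^2(N)$ is separable, it is enough to treat one $\zeta$, with
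$|X\zeta|\leq1$, and almost every $s\in A$.

Let $U_s=P_sX\zeta$. This is the limit of the Birkhoff averages of $X\zeta$, so
it is jointly measurable on $A\times N$ and $|U_s|\leq1$. By invariance,
$Z_sU_s=0$. Let $h_r$ be the flow of $X$ on $N$, which preserves the measure.
By strong continuity,
\[
m_s(\epsilon):=\sup_{0\leq r\leq\epsilon}\|U_s\circ h_r-U_s\|\leq2
\]
tends to $0$ with $\epsilon$ for each $s$, and hence also in $L^2(A)$.

Given $\delta$ and $L$, take $\sigma$ and $\chi=\chi_{s,L}$ from
Lemma~\ref{cutoff}, and set
\[
\epsilon=\frac{\delta^2}{2L},\qquad
V_s=\frac1\epsilon\int_0^\epsilon U_s\circ h_r\,dr,\qquad g_s=\chi V_s.
\]
In the metric defining $\rho$, a horizontal trajectory covers a distance
$\delta^2/2$ in time $\epsilon$. So the maps $h_r$, $0\leq r\leq\epsilon$, are
everywhere defined and are local translations on the open set
$\{(p,q):\rho(p),\rho(q)>\delta^2/2\}$. On this set, which contains the support
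of $\chi$, we therefore have
\[
Z_sV_s=0,\qquad XV_s=\epsilon^{-1}(U_s\circ h_\epsilon-U_s).
\]
Since $|V_s|\leq1$, it follows that $g_s\in\WW$ and
\[
\|Z_sg_s\|\leq\frac{\sigma}{L},\qquad
\|Xg_s\|\leq L\big(\sigma+2\delta^{-2}m_s(\epsilon)\big),\qquad
\|g_s-U_s\|\leq\sigma+m_s(\epsilon).
\]
The powers of $L$ cancel in Lemma~\ref{average}. Thus, for fixed $\delta$,
\[
\limsup_{L\to\infty}\Big\|\int_AXg_s\,ds\Big\|^2\leq2\pi\sigma^2.
\]
Since $P_s$ is an orthogonal projection,
\[
\int_A\|U_s\|^2\,ds=\int_A\la U_s,X\zeta\ra\,ds
=\int_A\la U_s-g_s,X\zeta\ra\,ds-\Big\la\int_AXg_s\,ds,\zeta\Big\ra.
\]
Letting $L\to\infty$, we find
$\int_A\|U_s\|^2\,ds\leq\sigma(\|X\zeta\|+\sqrt{2\pi}\,\|\zeta\|)$. As
$\sigma\to0$ when $\delta\to0$, we have $U_s=0$ for almost every $s\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $s$ be as in Lemma~\ref{invariant}, and let $u\neq0$ satisfy
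$u\circ F^s_t=e(\alpha t)u$ for all $t$. Then $u\otimes\bar u$ is invariant under
$F^s\times F^s$, so
\begin{equation}\label{tensor}
Xu\otimes\bar u+u\otimes X\bar u=0.
\end{equation}
Pair this in the second variable with a test function $v$ such that
$\int\bar uv=1$. The result is $Xu=cu$ for some $c\in\C$. Substituting in
\eqref{tensor} gives $c+\bar c=0$, so $c=2\pi i\xi$ with $\xi$ real. Since
$Z_su=2\pi i\alpha u$, we also have $Yu=2\pi i\eta u$ with $\eta=\alpha-s\xi$.
Hence $e(-\xi x-\eta y)u$ has zero gradient in every chart.
\end{proof}

\section{Weak mixing for interval exchange transformations}\label{iet}

Set $i_0=0$. As long as $i_k<d$ and $\pi(i_k+1)>1$, define $i_{k+1}$ by
\begin{equation}\label{chain}
\pi(i_{k+1})=\pi(i_k+1)-1.
\end{equation}
In words, $f(I_{i_{k+1}})$ lies immediately to the left of $f(I_{i_k+1})$. The
rule $i_k\mapsto i_{k+1}$ is injective and never produces $0$. So the sequence
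has no repetitions and stops at some $i_m$, with $m\geq1$ because $\pi(1)>1$.
Either $i_m=d$, or else $i_m<d$ and $\pi(i_m+1)=1$. In the second case $\pi$ is
of \emph{type W}.

\begin{thm}[Veech \cite{V2}]\label{veech}
If $\pi$ is of type W, then $f(\lambda,\pi)$ is weakly mixing for almost every
$\lambda\in\R^d_+$.
\end{thm}

A proof is given in the appendix. From now on we assume that $i_m=d$. Let
$S=\{i_0,\dots,i_m\}$, and define $\tau\in\Z^d$ by requiring that
$\beta_i(\tau)=0$ for $i\in S$ and $\beta_i(\tau)=-1$ for $i\notin S$.

Given $\lambda\in\R^d_+$ and $f=f(\lambda,\pi)$, build a translation surface
$M(\lambda)$ from the rectangles $R_i=\overline{I_i}\times[0,1]$, taken to be
disjoint, by gluing
\begin{enumerate}
\item the tops to the bottoms by $(x,1)\sim(f(x),0)$, after subdividing these
sides as needed;
\item the right side of $R_i$ to the left side of $R_{i+1}$, for $i\notin S$;
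\item the right side of $R_{i_{k+1}}$ to the left side of $R_{i_k+1}$, for
$0\leq k<m$.
\end{enumerate}
Since $i_0=0$ and $i_m=d$, each vertical side is used exactly once.

\begin{lemma}\label{suspension}
For $0<s<\min_i\lambda_i$, the flow $F^s$ on $M(\lambda)$ is the suspension of
$f(\lambda+s\tau,\pi)$ with roof function $1$.
\end{lemma}

\begin{proof}
The height grows at unit speed, so $F^s$ is the suspension with roof $1$ of its
time-one map on $I\times\{0\}$. We compute this map, ignoring finitely many
points. Let $x\in I_i$. If $x<\beta_i-s$, the orbit stays in $R_i$ and returns
at $x+s+w_i$. Otherwise it crosses into the rectangle $R_j$ glued to the right
of $R_i$, and returns at
\[
\gamma_{\pi(j)-1}+x+s-\beta_i.
\]
If $i\notin S$, then $j=i+1$ and this point is $x+s+w_{i+1}$. If $i\in S$, then
$\pi(j)-1=\pi(i)$ by \eqref{chain}, and it is $x+s+w_i$.

So, for each $i$, the time-one map translates the interval
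$[\beta_{i-1}(\lambda+s\tau),\beta_i(\lambda+s\tau))$ by $w_i+s$. The images tile
$I$. The $i$-th image begins at $\gamma_{\pi(i)-1}$ or at $\gamma_{\pi(i)-1}+s$,
so they come in the order prescribed by $\pi$.
\end{proof}

\begin{lemma}\label{nowave}
Assume that $\pi$ is not a rotation and that $\lambda_1,\dots,\lambda_d$ are
rationally independent. Then every plane wave on $M(\lambda)$ is a function of
the height alone.
\end{lemma}

\begin{proof}
Let the wave be non-zero and equal to $c_ie(\xi x+\eta y)$ in the interior of
$R_i$. Continuity across the horizontal sides gives
\begin{equation}\label{match}
c_ie(\eta)=c_je(\xi w_i)\qquad\text{whenever $f(I_i)$ and $I_j$ overlap.}
\end{equation}
Let $0<j<d$. By irreducibility and rational independence, $\beta_j$ is not one of
the $\gamma_k$. So some $f(I_i)$ overlaps both $I_j$ and $I_{j+1}$, and
$c_j=c_{j+1}$. Thus the $c_i$ are all equal, and it remains to see that $\xi=0$.

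Suppose that $\xi\neq0$. By \eqref{match}, the numbers
\[
D_i=w_{i+1}-w_i=\gamma_{\pi(i+1)-1}-\gamma_{\pi(i)},\qquad 1\leq i<d,
\]
all lie in $\xi^{-1}\Z$. One of them, with $\pi(i)=d$, is $\gamma_a-\gamma_d$ for
some $a<d$. One of them, with $\pi(i+1)=1$, is $-\gamma_b$ for some $b\geq1$.
These two are non-zero and commensurable. As $\gamma_1,\dots,\gamma_d$ are
rationally independent, this forces $a=0$. Hence every $D_i$ lies in
$\Q\gamma_d$. By rational independence again, $\pi(i+1)-1\equiv\pi(i)\pmod d$ for
$1\leq i<d$, contrary to the hypothesis.
\end{proof}

To pass from lines to the whole parameter space we use the following remark.

\begin{lemma}\label{fubini}
Let $B\subset\R^d_+$ be a Borel set and let $v\in\R^d$. Suppose that, for almost
every $\lambda\in\R^d_+$, we have $\lambda+sv\notin B$ for almost every
sufficiently small $s>0$. Then $B$ has measure zero.
\end{lemma}

\begin{proof}
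By the theorems of Lebesgue and Fubini,
$1_B(\lambda)=\lim_{r\to0^+}\frac1r\int_0^r1_B(\lambda+sv)\,ds$ for almost every
$\lambda$.
\end{proof}

The set of $\lambda$ for which $f(\lambda,\pi)$ is weakly mixing is Borel, and
the same is true for ergodicity. Indeed, both properties can be tested on the
Ces\`aro limits of countably many correlation sequences.

\subsection{Proof of Theorem A}

In view of Theorem~\ref{veech}, we may assume that $i_m=d$. Fix $\lambda$ with
rationally independent coordinates, and let $0<s<\min_i\lambda_i$ satisfy the
conclusion of Theorem~\ref{main} for $M(\lambda)$. Suppose that
$\phi\circ f(\lambda+s\tau,\pi)=e(\alpha)\phi$ with $\phi\in L^2(I)$ non-zero. By
Lemma~\ref{suspension}, the formula
\[
u(F^s_t(x,0))=e(\alpha t)\phi(x),\qquad x\in I,\quad 0\leq t<1,
\]
defines an eigenfunction of $F^s$. So $u$ is a plane wave, and by
Lemma~\ref{nowave} it depends only on the height $t$. Hence $\phi$ is constant.

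Thus $f(\lambda+s\tau,\pi)$ is weakly mixing for almost every small $s>0$, and
Lemma~\ref{fubini} completes the proof. \qed

\section{Translation flows}\label{flows}

\begin{thm}[Arana-Herrera, Chaika and Forni \cite{ACF}]\label{criterion}
Let $(M,\omega)$ be a connected translation surface. If the plane spanned by
$[\re\omega]$ and $[\im\omega]$ in $H^1(M,\R)$ contains no non-zero integer
class, then $F_\theta$ is weakly mixing for almost every $\theta$.
\end{thm}

\begin{proof}
By Theorem~\ref{main}, it suffices to show that a non-zero plane wave $u$ is
constant. Since $M_0$ is connected, $|u|$ is a positive constant. Hence
\[
\frac{du}{2\pi i\,u}=\xi\re\omega+\eta\im\omega
\]
has integer periods along loops in $M_0$, and these loops generate $H_1(M,\Z)$.
By hypothesis the class of this form is zero. The classes $[\re\omega]$ and
$[\im\omega]$ are linearly independent, because their cup product is the area
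of $M$. So $\xi=\eta=0$.
\end{proof}

\subsection{Proof of Theorem B}

The local coordinate on $\HH(\kappa)$ is the class of $\omega$ in
$H^1(M,\Sigma;\C)$, and this space projects linearly onto $H^1(M,\C)$. Fix a
non-zero class $n\in H^1(M,\Z)$. If $n$ lies in the span of $[\re\omega]$ and
$[\im\omega]$, then
\[
n\wedge[\re\omega]\wedge[\im\omega]=0\quad\text{in }\Lambda^3H^1(M,\R).
\]
Since $\dim H^1(M,\R)=2g\geq4$, this is a non-trivial polynomial condition, so it
defines a null set. There are countably many $n$, and countably many charts
cover the stratum. Therefore Theorem~\ref{criterion} applies to almost every
$(M,\omega)$. \qed

\appendix
\section{Permutations of type W}

We prove Theorem~\ref{veech}. Nothing in this appendix is a new result.
Lemma~\ref{ergodic} is contained in the work of Keane \cite{Ke}, Masur \cite{M}
and Veech \cite{V1}, and uses Masur's polygon. Lemma~\ref{gaps} is due to
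Boshernitzan \cite{B}. The final step is the argument of Veech \cite{V2}, in the
spirit of Boshernitzan and Nogueira \cite{BN}. The two lemmas hold for every
irreducible $\pi$.

Call $\lambda$ \emph{good} if its coordinates are rationally independent and
$f=f(\lambda,\pi)$ is ergodic. This property is invariant under scaling.

\begin{lemma}\label{ergodic}
Almost every $\lambda$ is good. If $\lambda$ is good, the points
$f^{-k}(\beta_j)$, with $k\geq0$ and $0<j<d$, are distinct and non-zero.
\end{lemma}

\begin{proof}
Let $v_i=i-\pi(i)$. Then $\beta_d(v)=\gamma_d(v)=0$ and, by irreducibility,
$\beta_j(v)<0<\gamma_j(v)$ for $0<j<d$. In particular all $w_i(v)$ are positive.

Consider the polygon with upper vertices $(\beta_i(\lambda),-\beta_i(v))$ and
lower vertices $(\gamma_i(\lambda),-\gamma_i(v))$. Glue its $i$-th upper side to
its $\pi(i)$-th lower side by translation. Projection along $Z_s$ to the
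horizontal axis takes the vertices to $\beta_i(\lambda+sv)$ and
$\gamma_i(\lambda+sv)$. So, for small $s$, the return map of $F^s$ to
$I\times\{0\}$ is $f(\lambda+sv,\pi)$. By Theorem~\ref{main}, for almost every
$s$ the indicator function of any $F^s$-invariant set is continuous inside the
polygon, and hence constant. The first assertion now follows from
Lemma~\ref{fubini}.

For $k\geq1$, $0\leq i<d$ and $0<j<d$, the number $f^k(\beta_i)-\beta_j$ is the
value at $\lambda$ of an integer linear form
$\gamma_a+w_{l_1}+\dots+w_{l_{k-1}}-\beta_j$. This form is positive at $v$, so it
does not vanish at a rationally independent $\lambda$. This gives the second
assertion.
\end{proof}

Let $\PP_n$ be the partition of $I$ cut out by the points $f^{-k}(\beta_j)$ with
$0\leq k<n$ and $0<j<d$. For good $\lambda$ it has $n(d-1)+1$ atoms. Let
$\epsilon_n$ be the length of the shortest one.

\begin{lemma}\label{gaps}
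For almost every $\lambda$, we have $\limsup_n n\epsilon_n>0$.
\end{lemma}

\begin{proof}
Fix $n\geq2$ and a good $\lambda^0$. Let $C$ be the set of $\lambda$ whose cut
points, labelled by $(k,j)$, are distinct, non-zero and in the same order as
those of $\lambda^0$. The order determines which $I_i$ contains each cut point.
So on $C$ the cut points, and the lengths $\ell_J$ of the atoms $J\in\PP_n$, are
given by fixed integer linear forms in $\lambda$. Conversely, if all the forms
$\ell_J$ are positive at $\lambda$, then the forms giving the cut points take
their values in the right order, and by induction on $k$ these values are the
cut points of $\lambda$. Thus $C$ is the convex cone where all $\ell_J$ are
positive. Finitely many disjoint cones of this kind cover the good parameters.

For $\lambda^0$, form the directed graph whose vertices are the atoms of
$\PP_{n-1}$, with one edge for each $J\in\PP_n$, going from the atom containing
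$J$ to the atom containing $f(J)$. By ergodicity the graph is connected. It has
$d-1$ more edges than vertices. So the \emph{circulations}, that is, the real
weights on the edges with equal inflow and outflow at each vertex, form a space
of dimension $d$. The vector $\ell(\lambda^0)=(\ell_J(\lambda^0))_J$ is a
circulation, and by rational independence so is $\ell(\lambda)$ for every
$\lambda\in\R^d$. The map $\ell$ is injective, since each $\lambda_i$ is a sum of
some of the $\ell_J$. Hence every circulation is in its image.

Because there is a positive circulation, each edge lies on a simple directed
cycle. A maximal linearly independent family of such cycles still covers all the
edges, and it has at most $d$ members. Its sum is a circulation with all weights
in $[1,d]$. After normalizing, we obtain a point $\lambda^*$ of the simplex
$\Delta=\{\lambda\in\R^d_+:\beta_d=1\}$ with $\ell_J(\lambda^*)\geq1/(d^2n)$ for
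all $J$.

For $0<\delta<1$, the homothety $\lambda\mapsto\delta\lambda^*+(1-\delta)\lambda$
maps $C\cap\Delta$ onto a subset of itself of relative measure
$(1-\delta)^{d-1}$, on which $n\epsilon_n\geq\delta/d^2$. Summing over the cones,
we see that this inequality holds on a proportion at least $(1-\delta)^{d-1}$ of
$\Delta$, for each $n$. So it holds for infinitely many $n$ on at least the same
proportion. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{veech}]
Let $\lambda$ be good, and let $n\to\infty$ along a sequence on which
$n\epsilon_n$ is bounded below. Put $\epsilon=\epsilon_n/2$. Suppose that
$\phi\circ f=e(\alpha)\phi$ with $\phi\neq0$. By ergodicity we may assume that
$|\phi|=1$. Extend $\phi$ by zero outside $I$, and let $A^+(z)$ and $A^-(z)$ be
its means on $(z,z+\epsilon)$ and $(z-\epsilon,z)$. We claim that
\begin{equation}\label{sides}
A^+(z)-A^-(z)\to0,\qquad|A^+(z)|\to1,\qquad
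\text{for } z\in\{\beta_j,\gamma_j\},\quad 0<j<d.
\end{equation}

For $z=\beta_j$, the open intervals $B_k$ of radius $\epsilon$ centered at
$f^{-k}(z)$, $0\leq k<n$, are disjoint, and $f$ translates $B_k$ onto $B_{k-1}$
for $k\geq1$. So the integral of $|\phi(x)-\phi(y)|$ over $B_k\times B_k$ does
not depend on $k$, and
\[
n\iint_{B_0\times B_0}|\phi(x)-\phi(y)|\,dx\,dy
\leq\int_{-2\epsilon}^{2\epsilon}\|\phi(\cdot+r)-\phi\|_{L^1}\,dr=o(\epsilon).
\]
Since $n\epsilon$ is bounded below, the mean of $|\phi(x)-\phi(y)|$ over
$B_0\times B_0$ tends to $0$, which gives \eqref{sides}. For $z=\gamma_j$, apply
the same argument to the i.e.t.\ $f^{-1}$. It has the same $\epsilon_n$, because
$f^n$ translates the atoms of $\PP_n$ onto those of the corresponding partition
for $f^{-1}$.

The eigenvalue equation gives
\[
A^+(\gamma_{\pi(i)-1})=e(\alpha)A^+(\beta_{i-1}),\qquad
A^-(\gamma_{\pi(i)})=e(\alpha)A^-(\beta_i),\qquad 1\leq i\leq d.
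\]
For $0\leq k<m$, use \eqref{sides} first at
$\gamma_{\pi(i_k+1)-1}=\gamma_{\pi(i_{k+1})}$ and then at $\beta_{i_{k+1}}$. This
is allowed since $0<i_{k+1}<d$ for a permutation of type W. We get
\[
A^+(\beta_{i_k})=A^-(\beta_{i_{k+1}})+o(1)=A^+(\beta_{i_{k+1}})+o(1).
\]
Hence $A^+(0)=A^+(\beta_{i_m})+o(1)$. On the other hand, $\pi(i_m+1)=1$ gives
$A^+(0)=e(\alpha)A^+(\beta_{i_m})$. As $|A^+(\beta_{i_m})|\to1$, we conclude that
$e(\alpha)=1$. By ergodicity, $\phi$ is constant.
\end{proof}

\end{document}
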